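\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ot}{\mathbin{\bar\otimes}}

\begin{document}

\title[Masas contained in no proper subfactor]{Maximal abelian subalgebras contained in no proper subfactor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ge asked whether a non-hyperfinite II$_1$ factor can have a hyperfinite maximal subfactor. We show that even an abelian subalgebra can leave no room for a larger proper subfactor: every separable McDuff factor, the hyperfinite one included, has a maximal abelian subalgebra that lies in no proper subfactor. We also construct a torsion-free property (T) group $G$ such that no nontrivial element of $G$ lies in a proper subfactor of $LG$. Finally, we find a malnormal subgroup $H<F_n$ such that $LH$ is maximal in $LF_n$, which answers two questions of Jiang. All the proofs use group relations of bounded length that keep occurring at infinity.
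\end{abstract}

\maketitle

\section{Introduction}

Throughout, groups are countable and II$_1$ factors have separable predual. Kadison asked in 1967 whether every self-adjoint element of a II$_1$ factor lies in a hyperfinite subfactor. In his account of Kadison's problems, Ge \cite{ge} added several questions on \textbf{maximal subfactors}, that is, proper subfactors with no intermediate von Neumann algebra. The first one asks whether a non-hyperfinite II$_1$ factor can have a hyperfinite maximal subfactor. We study the following question, which joins the two.

\begin{question}\label{q:main}
Can a maximal abelian subalgebra (masa) of a II$_1$ factor $M$ be contained in no proper subfactor of $M$? Equivalently, can one self-adjoint element generate $M$ as a factor?
\end{question}

The restriction to subfactors is needed. If $(p_i)_{i\in I}$ are orthogonal projections in a masa $A$ and $p_0=1-\sum_{i\in I}p_i$, then $A$ is contained in the block diagonal algebra
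\begin{equation}\label{eq:block}
\bigoplus_{i\in I}p_iMp_i\ \oplus\ Ap_0 .
\end{equation}

Popa \cite{popa} answered Kadison's question negatively by proving that the generator masa of a free group factor is maximal amenable. Many maximal amenable masas are now known, for instance in certain McDuff factors \cite{shen} and in group factors \cite{bc}. These theorems exclude only amenable intermediate algebras. The generator masa itself lies in many proper subfactors.

Ge's questions were answered by Jiang and Skalski \cite{js} and by Jiang \cite{jiang}, who showed that suitable maximal subgroups $H<G$ give maximal subalgebras $LH\subset LG$. The arguments in \cite{jiang} need the intersections $H\cap gHg^{-1}$ to have small relative commutant. They do not apply when $H$ is abelian, or when $H$ is \textbf{malnormal}, meaning that $H\cap gHg^{-1}=\{e\}$ for all $g\notin H$. We know of no earlier example for Question \ref{q:main}.

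Our main result gives examples in every McDuff factor, that is, in every II$_1$ factor $M$ with $M\cong M\ot R$, where $R$ is the hyperfinite II$_1$ factor.

\begin{thm}\label{thm:mcduff}
Every McDuff factor has a masa that is contained in no proper subfactor.
\end{thm}

\begin{cor}\label{cor:dense}
In a McDuff factor, the self-adjoint elements that lie in no proper subfactor are norm dense among all self-adjoint elements.
\end{cor}

The proof starts from an explicit masa of $R$, whose singularity goes back to Dixmier \cite{dixmier}. For $\Bbbk=\mathbb Q$ it appears in \cite[Section 4]{jiang} as an example of a maximal subgroup whose algebra is not maximal. It turns out that its only intermediate algebras are the unavoidable ones.

\begin{thm}\label{thm:affine}
Let $\Bbbk$ be a countably infinite field, $M=L(\Bbbk\rtimes\Bbbk^\times)\cong R$ and $A=L(\Bbbk^\times)$. Then every von Neumann algebra between $A$ and $M$ has the form \eqref{eq:block}.
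\end{thm}

The phenomenon does not depend on central sequences, and it can hold for all elements of a group at once. In a Tarski monster, a cyclic subgroup lies in no proper non-abelian subgroup. Here is a counterpart for subfactors.

\begin{thm}\label{thm:monster}
Every non-elementary torsion-free hyperbolic group has a torsion-free, simple, I.C.C. quotient $G$ such that no proper subfactor of $LG$ contains any $u_g$ with $g\neq e$. In particular, such a group $G$ can have property (T).
\end{thm}

Jiang \cite[Section 5.3]{jiang} asked whether a maximal subgroup of infinite index in $F_n$ must meet each of its conjugates in an infinite group. He also asked whether a maximal subfactor of infinite index in $LF_n$ must meet each of its unitary conjugates in a diffuse algebra. The analogue of the first question for $PSL_n(\mathbb Z)$, $n\geq3$, has a negative answer by Gelander and Meiri \cite{gm}. We answer both questions negatively.

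\begin{thm}\label{thm:free}
For every $n\geq2$, the free group $F_n$ has a malnormal subgroup $H$ of infinite index such that $LH$ is a maximal subfactor of $LF_n$. In particular, $H$ is a maximal subgroup, and $u_g(LH)u_g^*\cap LH=\mathbb C1$ for all $g\notin H$.
\end{thm}

\paragraph{\textbf{On the method}} Let $LH\subset Q\subset LG$. If $x_1,\dots,x_{k-1}\in Q$ and $x_k\perp Q$, then $\tau(x_1u_{h_1}\cdots x_ku_{h_k})=0$ for all $h_i\in H$. We let $(h_i)$ tend to infinity along the solutions of a fixed equation $g_1h_1\cdots g_kh_k=e$. In the limit, only the Fourier coefficients of $x_i$ on $Hg_iH$ survive. For abelian $H$, this shows that $Q$ is closed under a second multiplication, namely composition of integral kernels. In the affine group, these relations express a failure of higher order mixing of the kind discovered by Ledrappier \cite{led}. (The underlying action of $\Bbbk^\times$ on the dual of $\Bbbk$ is also used in \cite{jx}, to study invariant subalgebras.) To pass from $R$ to $P\ot R$, we place over the spectrum of $L(\Bbbk^\times)$ a field of abelian subalgebras of $P$ that keeps varying at all scales.

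Section \ref{sec:prelim} develops the second multiplication. Theorems \ref{thm:affine} and \ref{thm:mcduff} are proved in Section \ref{sec:mcduff}, Theorem \ref{thm:monster} in Section \ref{sec:monster}, and Theorem \ref{thm:free} in Section \ref{sec:free}. These three sections are independent of each other. Section \ref{sec:remarks} lists some open questions.

\paragraph{\textbf{Notations}}
\begin{itemize}
\item $E_Q$ is the trace preserving conditional expectation onto $Q$, and $M\ominus Q=\ker E_Q$.
\item For $x\in P\ot LG$ we write $x=\sum_f\hat x(f)u_f$ with $\hat x(f)\in P$.
\item A symmetry is a self-adjoint unitary. For a vector $\xi$ in a bimodule, $[y,\xi]=y\xi-\xi y$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

In this section, $H$ is an infinite, proper, malnormal subgroup of $G$. Then $G$ is I.C.C. Let $P$ be $\mathbb C$ or a II$_1$ factor, and put
\[
M=P\ot LG,\qquad D=P\ot LH .
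\]

\subsection{Rigid polygons}

\begin{lem}\label{lem:approx}
Let $x_1,\dots,x_k\in M\ominus D$ and $\varepsilon>0$. There are elements $x_i'$, with Fourier support in a finite subset of $G\setminus H$, such that $\|x_i'\|\leq2\|x_i\|$, $\|x_i-x_i'\|_2<\varepsilon$, and
\[
|\tau(x_1u_{h_1}\cdots x_ku_{h_k})-\tau(x'_1u_{h_1}\cdots x'_ku_{h_k})|<\varepsilon
\quad\text{for all }h_1,\dots,h_k\in H.
\]
\end{lem}
\begin{proof}
Approximate $x_i$ by a finitely supported element using Kaplansky's theorem, and subtract the expectation of that element onto $D$. Replacing the factors one at a time gives a bound that does not depend on the $h_i$.
\end{proof}

For the rest of the section, $H$ is abelian. If $g_1h_1\cdots g_kh_k=e$ with $h_i\in H$, then the same relation holds with $g_i$ replaced by
\begin{equation}\label{eq:gauge}
f_i=b_ig_ib_{i+1}^{-1},\qquad b_1,\dots,b_k\in H,\quad b_{k+1}=b_1 .
\end{equation}

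\begin{definition}\label{def:rigid}
Let $H_0$ be an infinite subgroup of $H$. We say that $(G,H,H_0)$ has \textbf{rigid $k$-gons} if, for all $g_1,\dots,g_k\in G\setminus H$ and every finite set $S\subset G\setminus H$, there are $h_1,\dots,h_k\in H_0$ such that
\begin{itemize}
\item[(1)] $g_1h_1\cdots g_kh_k=e$;
\item[(2)] every $(f_1,\dots,f_k)\in S^k$ with $f_1h_1\cdots f_kh_k=e$ has the form \eqref{eq:gauge}.
\end{itemize}
\end{definition}

\subsection{Kernels}

Let $\cP=P\ot B(\ell^2H)$, with its natural semifinite trace $\Tr$. We regard $D$ as a subalgebra of both $M$ and $\cP$. For $g\notin H$ and $x\in M$, define the matrix
\[
K_g(x)=\big(\hat x(bgc^{-1})\big)_{b,c\in H}.
\]
It is a submatrix of the matrix of $x$ in $P\ot B(\ell^2G)$, so $K_g(x)\in\cP$ and $\|K_g(x)\|\leq\|x\|$. By malnormality, the map $(b,c)\mapsto bgc^{-1}$ is injective. Hence $K_g$ extends to a unitary from $L^2(P)\otimes\ell^2(HgH)$ onto $L^2(\cP)$, and vanishes on the other double cosets. Direct calculation gives, for $d,d'\in D$ and $b,c\in H$,
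\begin{equation}\label{eq:K}
\begin{gathered}
K_g(dxd')=dK_g(x)d',\qquad K_g(x)^*=K_{g^{-1}}(x^*),\\
K_{bgc}(x)=u_b^*K_g(x)u_c^* .
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:kernel}
Suppose that $(G,H,H_0)$ has rigid $k$-gons for some odd $k\geq3$. Let $Q$ be a von Neumann algebra with $LH_0\subset Q\subset M$. Then $E_D(Q)\subset Q$, and there is a weakly closed $*$-subalgebra $\cN\subset\cP$, possibly zero or non-unital, with the following properties.
\begin{itemize}
\item[(1)] $\Tr$ is semifinite on $\cN$, and $\cN$ is a bimodule over $LH$ and over $Q\cap D$.
\item[(2)] An element $x\in M\ominus D$ lies in $Q$ if and only if $K_g(x)\in\cN$ for all $g\notin H$.
\end{itemize}
\end{proposition}
\begin{proof}
Malnormality gives $(LH_0)'\cap M=D$. So $E_D(x)$ lies in the $\|\cdot\|_2$-closed convex hull of $\{u_hxu_h^*:h\in H_0\}$. It follows that $E_D$ preserves both $Q$ and $M\ominus Q$.

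Let $\cK_0$ be the linear span of $\{K_g(x):g\notin H,\ x\in Q\}$, and let $\cK$ be its closure in $L^2(\cP)$. Let $\cL$ be the closed span of $\{K_g(y):g\notin H,\ y\in M\ominus Q\}$. All three spaces are self-adjoint.

Let $T\in\cL^\perp$, and let $\zeta$ be the vector supported on $HgH$ with $K_g(\zeta)=T$. Then $\langle y,\zeta\rangle=\langle K_g(y),T\rangle=0$ for all $y\in M\ominus Q$. Thus
\begin{equation}\label{eq:perp}
\zeta\in L^2(Q),\qquad\text{and in particular}\qquad \cL^\perp\subset\cK .
\end{equation}

\textbf{Claim.} Every product of $k-1$ elements of $\cK_0$ lies in $\cL^\perp$.

Fix $g_1,\dots,g_k\notin H$. Suppose first that $x_1,\dots,x_k$ are supported in a finite set $S\subset G\setminus H$, and choose $h_i$ as in Definition \ref{def:rigid}. Then
\begin{align*}
\tau(x_1u_{h_1}\cdots x_ku_{h_k})
&=\sum_{b_1,\dots,b_k\in H}\tau\big(\hat x_1(b_1g_1b_2^{-1})\cdots\hat x_k(b_kg_kb_1^{-1})\big)\\
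&=\Tr\big(K_{g_1}(x_1)\cdots K_{g_k}(x_k)\big).
\end{align*}
The last expression is $\|\cdot\|_2$-continuous on bounded sets.

Now let $x_1,\dots,x_{k-1}\in Q$ and $x_k\in M\ominus Q$. Subtracting $E_D(x_i)$ changes neither these conditions nor the kernels, so assume $x_i\in M\ominus D$. We have $\tau(x_1u_{h_1}\cdots x_ku_{h_k})=0$ for all $h_i\in H_0$. Lemma \ref{lem:approx} and the formula above give $\Tr(K_{g_1}(x_1)\cdots K_{g_k}(x_k))=0$. This proves the Claim.

Let $T=T^*\in\cK_0$. By the Claim and \eqref{eq:perp},
\[
T^{k-2}\cK\subset\cL^\perp\subset\cK .
\]
Since $k-2$ is odd, $T$ is a continuous function of $T^{k-2}$, and so $T\cK\subset\cK$. The vector $T\in\cK$ is orthogonal to the kernel of left multiplication by $T$. It therefore lies in the closure of $T^{k-2}\cK$, hence in $\cL^\perp$. We conclude that $\cK=\cL^\perp$ and $\cK_0\cK\subset\cK$.

Let $\cN$ be the weak closure of the $*$-algebra $\mathcal A\subset\cK$ generated by $\cK_0$. Then (1) follows from $\mathcal A\subset L^2(\cP)$ and \eqref{eq:K}. Also $\cN\cK\subset\cK$. Take a bounded net $a_j\in\mathcal A$ converging $*$-strongly to the unit of $\cN$. For $z\in\cN\cap L^2(\cP)$ we get $z=\lim za_j\in\cK=\cL^\perp$. So if $x\in M\ominus D$ has all its kernels in $\cN$, then by \eqref{eq:perp} each of its double coset components lies in $L^2(Q)$, and $x\in Q$. The converse in (2) holds by the definition of $\cN$.
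\end{proof}

\begin{cor}\label{cor:scalar}
In Proposition \ref{prop:kernel}, let $P=\mathbb C$. Then
\[
Q=\bigoplus_{i\in I}p_iMp_i\oplus B,
\]
where the $p_i$ are orthogonal projections in $LH$, $p_0=1-\sum_{i\in I} p_i$, and $(LH_0)p_0\subset B\subset(LH)p_0$. If $Q$ is a factor, then $Q=M$.
\end{cor}
\begin{proof}
The unit $p$ of $\cN$ commutes with $LH$, which is a masa of $B(\ell^2H)$. So $p\in LH$ and $(LH)p\subset\cN$. The commutant of $\cN$ on $p\ell^2H$ is therefore contained in $(LH)p$, and equals the center of $\cN$. As $\cN$ is generated by compact operators, we get $\cN=\bigoplus_{i\in I}B(p_i\ell^2H)$ with $0\neq p_i\in LH$.

By (2), an element $x\in M\ominus LH$ lies in $Q$ exactly when $x=\sum_ip_ixp_i$. Take $x=p_iu_gp_i$ with $g\notin H$. For $a\in LH$, both $ax$ and $x^*$ lie in $Q$, and hence so does $E_{LH}(axx^*)=\tau(p_i)ap_i$. Thus $p_iMp_i\subset Q$, and the description follows. If $p_0\neq0$, then $B$ is a diffuse abelian summand of $Q$. This gives the last assertion.
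\end{proof}

\section{McDuff factors}\label{sec:mcduff}

\subsection{The affine group}

In this section, $G=\Bbbk\rtimes\Bbbk^\times$ and $H=\Bbbk^\times$. Write $(\alpha,\beta)$ for the map $x\mapsto\alpha x+\beta$, so that $H=\{(\alpha,0)\}$. The subgroup $H$ is malnormal, since only the identity fixes two points. As $G$ is solvable and I.C.C., we have $LG\cong R$.

\begin{lem}\label{lem:affine}
$(G,H,H)$ has rigid $3$-gons.
\end{lem}
\begin{proof}
Let $g_i=(\alpha_i,\beta_i)$ with $\beta_i\neq0$. For $s\neq0,-\beta_1/\beta_2$, define $s'\neq0$ by $\beta_1+s\beta_2+s'\beta_3=0$, and put
\[
h_1=(s/\alpha_1,0),\qquad h_2=(s'/(s\alpha_2),0),\qquad h_3=(1/(s'\alpha_3),0).
\]
Any $f_i\notin H$ can be written as $(\lambda_i\alpha_i,\nu_i\beta_i)$ with $\lambda_i,\nu_i\neq0$. Then
\[
f_1h_1f_2h_2f_3h_3=\big(\lambda_1\lambda_2\lambda_3,\ (\nu_1-\lambda_1\lambda_2\nu_3)\beta_1+\lambda_1(\nu_2-\lambda_2\nu_3)s\beta_2\big).
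\]
This is $e$ when $f_i=g_i$. If it is $e$ for two values of $s$, then $\lambda_i=\nu_i/\nu_{i+1}$ for all $i$ modulo $3$. This is \eqref{eq:gauge} with $b_i=(\nu_i,0)$. So for a given finite set $S$, all but finitely many $s$ work.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
Combine Lemma \ref{lem:affine} and Corollary \ref{cor:scalar}.
\end{proof}

\subsection{A tree of abelian subalgebras}

Any McDuff factor can be written as $M=P\ot LG$, where
\[
P=P_0\ot\overline{\bigotimes_{j\geq1}}\,(M_2\otimes M_2)
\]
and $P_0$ is a II$_1$ factor. Let $P_j$ be generated by $P_0$ and the first $j$ pairs of matrix algebras. For $j\geq1$ and $t\in\mathbb Z/2$, let $\sigma(j,t,0)$ and $\sigma(j,t,1)$ be anticommuting symmetries in the $t$-th copy of $M_2$ in the $j$-th pair. The last argument is also read modulo $2$.

We will choose finite sets $\Omega_j$ inductively. A \textbf{vertex} of level $|c|=j$ is a sequence
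\[
c\in\prod_{i\leq j}(\mathbb Z/2\times\mathbb Z/2\times\Omega_i).
\]
The vertices form a rooted tree. To each vertex we attach a matrix algebra $N_c\subset P_{|c|}$ and a finite abelian group $\Lambda_c$ of symmetries spanning a masa of $N_c$. At the root, these are $\mathbb C$ and $\{1\}$.

Suppose that $|c|=j-1$, and that symmetries $d(c,\omega)\in N_c'\cap P_{j-1}$ have been chosen for $\omega\in\Omega_j$. For the child $c'=(c,(t,s,\omega))$, put
\begin{align*}
a_{c'}&=d(c,\omega)\,\sigma(j,t,s+1),& a^\sharp_{c'}&=\sigma(j,t,s),\\
b_{c'}&=\sigma(j,t+1,s),& b^\sharp_{c'}&=\sigma(j,t+1,s+1).
\end{align*}
Each row is an anticommuting pair of symmetries. The two rows commute with each other and with $N_c$. Let $N_{c'}\cong N_c\otimes M_4$ be generated by $N_c$ and these four symmetries, and let $\Lambda_{c'}=\langle\Lambda_c,a_{c'},b_{c'}\rangle$.

It remains to choose $\Omega_j$ and $d(c,\omega)$. When a vertex $C$ is created, fix a countable set of self-adjoint contractions in $\bigcup_l(N_C'\cap P_l)$ that is $\|\cdot\|_2$-dense among the self-adjoint contractions of $N_C'\cap P$. A \textbf{task} is a triple $(C,y,L)$, with $y$ in this set and $L\geq1$ an integer. We carry out one task at each level. We arrange that every task is carried out at some level $l+1$ with $l\geq|C|$ and $y\in P_l$.

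To carry out $(C,y,L)$ at level $l+1$, let $c$ be a descendant of $C$ of level $l$. Choose a self-adjoint orthonormal basis $w_1,\dots,w_m$ of the matrix algebra $N_C'\cap N_c$, where $m=16^{\,l-|C|}$. Write
\begin{equation}\label{eq:expand}
y=\sum_iw_iy_i,\qquad y_i=y_i^*\in N_c'\cap P_l .
\end{equation}
Then $\sum_iy_i^2=E_{N_c'\cap P}(y^2)\leq1$. For $r\in\{\pm1\}^m$, put $Y(c,r)=\sum_ir_iy_i$. Define
\begin{gather*}
\Omega_{l+1}=\{\pm1\}^m\times\{-L^2+1,\dots,L^2\},\\
d(c,(r,n))=\operatorname{sgn}\big(Y(c,r)-n/L\big),
\end{gather*}
where $\operatorname{sgn}0=1$. For the other vertices $c$ of level $l$, put $d(c,\omega)=1$.

We write $\mathbb E$ for uniform averages. Expanding the fourth power gives
\[
\mathbb E_r\tau(Y(c,r)^4)\leq3\tau\big((\textstyle\sum_iy_i^2)^2\big)\leq3 .
\]
For real $x$, the number $L\,\mathbb E_n\operatorname{sgn}(x-n/L)$ is $\lfloor Lx\rfloor/L$ truncated to $[-L,L]$. It differs from $x$ by at most $(1+x^2)/L$. Hence
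\begin{equation}\label{eq:slice}
\Big(\mathbb E_r\big\|Y(c,r)-L\,\mathbb E_nd(c,(r,n))\big\|_2^2\Big)^{1/2}\leq3/L .
\end{equation}

The next lemma says that the abelian groups below a vertex, taken together, control a whole relative commutant.

\begin{lem}\label{lem:tree}
Let $\xi$ be a vector in a Hilbert $P$-bimodule such that $\|y\xi\|,\|\xi y\|\leq\|y\|_2$ for all $y\in P$. Put $\varepsilon_c=\max_{a\in\Lambda_c}\|[a,\xi]\|$. Let $C$ be a vertex and $0<\varepsilon\leq1$. Suppose that, for each $l\geq|C|$, the average of $\varepsilon_c^2$ over the descendants $c$ of $C$ of level $l$ is at most $\varepsilon^2$. Then $\xi$ is within $60\sqrt\varepsilon$ of a vector commuting with $\Lambda_C'\cap P$.
\end{lem}
\begin{proof}
Consider a task $(C,y,L)$, carried out at level $l+1$. Let $c$ range over the descendants of $C$ of level $l$. Let $\Gamma_c$ be the finite group generated by the symmetries $a,b,a^\sharp,b^\sharp$ of the vertices on the path from $C$ to $c$, excluding $C$. It spans $N_C'\cap N_c$.

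Let $\iota_1$ be the permutation of these descendants that changes $t$ at every level greater than $|C|$. Let $\iota_2$ do the same with $s$. The elements $a^\sharp$ on the path to $c$ are the elements $b$ on the path to $\iota_1c$. The elements $b^\sharp$ on the path to $c$ are the elements $b$ on the path to $\iota_2c$. Thus
\[
\Gamma_c\subset\pm\Lambda_c\Lambda_{\iota_1c}\Lambda_{\iota_2c}.
\]
Put $\xi_c=\mathbb E_{v\in\Gamma_c}v\xi v^*$. This vector commutes with $N_C'\cap N_c$ and satisfies the same $\|\cdot\|_2$-bounds as $\xi$. Moreover,
\begin{equation}\label{eq:xic}
\big(\mathbb E_c\|\xi-\xi_c\|^2\big)^{1/2}\leq3\varepsilon .
\end{equation}

For all $t,s$ we have $d(c,\omega)=a_{(c,(t,s,\omega))}\,b_{(c,(t+1,s+1,\omega))}$. The hypothesis at level $l+1$ and \eqref{eq:xic} give
\begin{equation}\label{eq:d}
\big(\mathbb E_{c,\omega}\|[d(c,\omega),\xi_c]\|^2\big)^{1/2}\leq2\varepsilon+6\varepsilon .
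\end{equation}

By \eqref{eq:expand}, $[y,\xi_c]=\sum_iw_i[y_i,\xi_c]$. The vectors $[y_i,\xi_c]$ commute with $N_C'\cap N_c$. For any two vectors $\zeta,\zeta'$ commuting with this matrix algebra, the functional $w\mapsto\langle w\zeta,\zeta'\rangle$ on it is tracial, so it equals $\tau(w)\langle\zeta,\zeta'\rangle$. Therefore
\[
\|[y,\xi_c]\|^2=\sum_i\|[y_i,\xi_c]\|^2=\mathbb E_r\|[Y(c,r),\xi_c]\|^2 .
\]
Average over $c$ and use \eqref{eq:slice}, \eqref{eq:d} and \eqref{eq:xic}. We obtain
\[
\|[y,\xi]\|\leq 6/L+8L\varepsilon+6\varepsilon .
\]
For $L=\lceil\varepsilon^{-1/2}\rceil$, this is at most $28\sqrt\varepsilon$. By density, the bound holds for every self-adjoint contraction $y\in N_C'\cap P$.

It follows that $\|[u,\xi]\|\leq57\sqrt\varepsilon$ for all $u$ in the group $\Lambda_C\cdot\mathcal U(N_C'\cap P)$, which generates $\Lambda_C'\cap P$. The vector of minimal norm in the closed convex hull of the vectors $u\xi u^*$ is the one we need.
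\end{proof}

\subsection{The masa}

Let $(X,\mu)$ be the space of infinite branches of the tree, with the product of the uniform measures. We identify a vertex with its cylinder set. Since $\mu$ has no atoms, we may identify $LH\subset B(\ell^2H)$ with $L^\infty(X)\subset B(L^2X)$. Then
\[
D=P\ot L^\infty(X),\qquad\cP=P\ot B(L^2X).
\]
The elements $a\otimes1_c$, for all vertices $c$ and all $a\in\Lambda_c$, commute with each other. \textbf{Let $A$ be any masa of $D$ containing them.} It contains $L^\infty(X)$, whose relative commutant is $D$ both in $M$ and in $\cP$. So $A$ is a masa of $M$ and of $\cP$.

The last step of the next proof is a version of Christensen's averaging argument \cite{christensen}.

\begin{proposition}\label{prop:semifinite}
Let $\cN$ be a subfactor with $A\subset\cN\subset\cP$ on which $\Tr$ is semifinite. Then $\cN=\cP$.
\end{proposition}
\begin{proof}
Let $\cP_1=\langle\cP,e_\cN\rangle$ be the basic construction, with its trace $\Tr_1(xe_\cN y)=\Tr(xy)$. For $z\in\cP\cap L^2(\cP)$, put
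\[
\delta(z)=\|[z,e_\cN]\|_{2,\Tr_1}=\sqrt2\,\|z-E_\cN(z)\|_2 .
\]
For a vertex $C$, let $\eta_C=\mu(C)^{-1/2}1_C\in L^2X$ and $f_C=1\otimes|\eta_C\rangle\langle\eta_C|$.

\textbf{Step 1: $\inf_C\delta(f_C)=0$.}
Choose an injective positive operator $T\in\cN\cap L^2(\cP)$ and an orthonormal basis $(e_n)$ of $L^2X$. The $n$-th column of $T$ is a function $T_n\colon X\to L^2(P)$, and $\|T\|_2^2=\int\sum_n\|T_n(x)\|_2^2\,d\mu(x)$. Put
\[
z(x)=\sum_nT_n(x)T_n(x)^*\in L^1(P).
\]
The kernel projections of the $z(x)$ form a projection $q\in D$ with $qT=0$. So $z(x)$ is injective for almost every $x$.

By martingale convergence, we can fix such an $x$ for which
\[
\frac1{\mu(C)}\int_C\sum_n\|T_n(x')-T_n(x)\|_2^2\,d\mu(x')\longrightarrow0
\]
as $C$ runs along the branch $x$. Put $T_C=\sum_nT_n(x)\otimes|\eta_C\rangle\langle e_n|$. The displayed quantity is $\|T_C-\mu(C)^{-1/2}1_CT\|_2^2$. Since $1_CT\in\cN$, the distance from $T_C$ to $L^2(\cN)$ tends to $0$. Note that $|T_C^*|=z(x)^{1/2}f_C$.

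Let $\varphi_j(t)=\min(j|t|,1)$. For self-adjoint $V,W$ in $L^2$, we have the standard inequality $\|\varphi_j(V)-\varphi_j(W)\|_2\leq j\|V-W\|_2$. Applied to $2\times2$ matrices, it shows that $V\mapsto\varphi_j(|V^*|)$ is Lipschitz on $L^2(\cP)$. This map preserves $L^2(\cN)$. So for each $j$, the distance from $\varphi_j(z(x)^{1/2})f_C$ to $L^2(\cN)$ tends to $0$. Since $\|\varphi_j(z(x)^{1/2})-1\|_2\to0$ as $j\to\infty$, Step 1 follows.

\textbf{Step 2: an almost central vector.}
Let $0<\varepsilon\leq1$, and choose $f=f_C$ with $\delta(f)\leq\varepsilon/2$. Identify $P$ with $f\cP f$. In the $P$-bimodule $fL^2(\cP_1)f$, the vector $\xi=fe_\cN f$ satisfies
\[
\|y\xi\|,\|\xi y\|\leq\|y\|_2,\qquad\|[y,\xi]\|\leq\delta(yf)\qquad(y\in P).
\]
Let $c$ range over the $n$ descendants of $C$ of a given level. Put
\[
v_c=1\otimes|\eta_c\rangle\langle\eta_C|=\sqrt n\,1_cf .
\]
Since $1_c\in\cN$, we have
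\[
\mathbb E_c\,\delta(v_c)^2=2\sum_c\|1_c(f-E_\cN(f))\|_2^2=\delta(f)^2 .
\]
For $a\in\Lambda_c$ we have $af=v_c^*(a\otimes1_c)v_c$, where $\|v_c\|=1$ and $a\otimes1_c\in\cN$. So $\delta(af)\leq2\delta(v_c)$. By Lemma \ref{lem:tree}, $\xi$ is within $60\sqrt\varepsilon$ of a vector commuting with $\mathcal B=(\Lambda_C'\cap P)f$.

\textbf{Step 3: the index is one.}
We have $\mathcal B=\bigoplus_ip_i\cP p_i$ for finitely many projections $p_i$ with sum $f$. As the factor $\cN$ contains a masa of $\cP$, we have $\cN'\cap\cP=\mathbb C$, and hence $\cP'\cap\cP_1=\mathbb C$. So $\mathcal B'\cap f\cP_1f=\bigoplus_i\mathbb Cp_i$.

On the factor $\cP$ we have $\Tr_1=\kappa\Tr$ for some $\kappa\in[1,\infty]$. The projection of $\xi$ onto the space of $\mathcal B$-central vectors therefore has squared norm
\[
\sum_i\frac{\Tr_1(p_ie_\cN)^2}{\Tr_1(p_i)}=\frac{\Tr(f)}\kappa=\frac1\kappa .
\]
On the other hand, $\|\xi\|^2=\|E_\cN(f)\|_2^2\geq1-\varepsilon^2$. By Step 2,
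\[
1-\varepsilon^2-1/\kappa\leq3600\,\varepsilon .
\]
Letting $\varepsilon\to0$ gives $\kappa=1$. Then $\Tr_1(q(1-e_\cN)q)=0$ for every finite projection $q\in\cP$, so $e_\cN=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mcduff}]
Let $Q$ be a subfactor with $A\subset Q\subset M$. By Lemma \ref{lem:affine}, Proposition \ref{prop:kernel} provides an algebra $\cN$. It is nonzero, since otherwise $Q\subset D$ and $LH$ would be central in $Q$.

Let $z$ be a central projection of $\cN$. For $d\in Q\cap D$, both $dz$ and $zd$ lie in $\cN$, so $dz=zdz=zd$. In particular, $z\in A'\cap\cP=A$. If $x\in Q$ and $E_D(x)=0$, then $K_g(zx-xz)=0$ for all $g\notin H$, so $z$ commutes with $x$ in $M$. Thus $z$ is central in $Q$, and $z\in\{0,1\}$.

Hence $\cN$ is a unital subfactor of $\cP$. Being an $A$-bimodule, it contains $A$. Proposition \ref{prop:semifinite} gives $\cN=\cP$. So $Q$ contains $M\ominus D$, which generates $M$.
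\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
It suffices to approximate a self-adjoint element $h$ with finite spectrum. The masa $A$ is diffuse, so after a unitary conjugation it contains $h$. If $a$ is a self-adjoint generator of $A$, then $h+ta$ generates $A$ for all small $t>0$.
\end{proof}

\section{Monsters from hyperbolic groups}\label{sec:monster}

We now impose rigid polygons on a hyperbolic group, following the scheme by which Olshanskii \cite{ols} constructs Tarski monsters. The number $k$ of sides must stay fixed throughout the construction. So we need a small cancellation ratio that does not depend on the group.

Let $\Gamma$ be a torsion-free hyperbolic group with a fixed finite generating set. We use standard facts on quasi-geodesics and centralizers from \cite{bh}. For $r\neq e$, let $\|r\|$ be the minimal length of a conjugate of $r$. A \textbf{line} of $r$ is an $r$-invariant path in the Cayley graph, labelled periodically by a word for such a shortest conjugate. Lines are quasi-geodesics with constants depending only on $\Gamma$.

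\subsection{Small cancellation}

We use the following form of Greendlinger's lemma, which originates in \cite{ols}. It is \cite[Lemma 4.4]{osin} with $\lambda=1$, $c=0$ and $\mu=1/200$.

\begin{thm}[Olshanskii, Osin]\label{thm:green}
There are constants $\epsilon,\rho$, depending on $\Gamma$, with the following property. Let $W$ be a word of length $T\geq\rho$ whose cyclic shifts are geodesic, and let $\mathcal R$ be the set of cyclic shifts of $W^{\pm1}$. Suppose that whenever prefixes $U_1,U_2$ of $W_1,W_2\in\mathcal R$ satisfy $U_2=yU_1z$ in $\Gamma$, with $|y|,|z|\leq\epsilon$ and $\max|U_i|\geq T/200$, we have $W_2=yW_1y^{-1}$ in $\Gamma$.

Then every geodesic word for a nontrivial element of the normal closure $\langle\!\langle W\rangle\!\rangle$ has a subword equal in $\Gamma$ to $yUz$, where $|y|,|z|\leq\epsilon$ and $U$ is a prefix of length greater than $0.93T$ of a word in $\mathcal R$.
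\end{thm}

Below, $N\to\infty$ is a parameter, and $O(1)$ denotes a bound independent of $N$.

\begin{lem}\label{lem:sc}
Let $r=r_N$ be elements with lines $Y=Y_N$ and with $T=\|r\|\to\infty$. Suppose that for each $\kappa$, the following holds for large $N$:
\begin{itemize}
\item[$(*)$] if a subpath of $Y$ of diameter at least $T/200$ lies in the $\kappa$-neighborhood of $xY$, then $x\in\langle r\rangle$.
\end{itemize}
Then the following hold for large $N$.
\begin{itemize}
\item[(1)] Every nontrivial $w\in\langle\!\langle r\rangle\!\rangle$ has $|w|\geq0.9T$. If moreover $|w|\leq1.5T$, then $w$ is conjugate to $r^{\pm1}$.
\item[(2)] The group $\bar\Gamma=\Gamma/\langle\!\langle r\rangle\!\rangle$ is torsion-free and hyperbolic.
\end{itemize}
\end{lem}
\begin{proof}
In the situation of Theorem \ref{thm:green}, the lines of $W_2$ and $yW_1y^{-1}$ are translates of $Y$. They travel together, in the same direction, for a distance of at least $T/200$. By $(*)$, the two elements are equal. So the theorem applies.

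(1) The subword it provides has length at least $0.9T$. Replace $U$ by the inverse of the rest of the relator. This multiplies $w$ by a conjugate of $r^{\pm1}$ and shortens it by at least $0.8T$. If $|w|\leq1.5T$, the result is too short to be nontrivial.

(2) Let $V$ be a nonempty word that is trivial in $\bar\Gamma$. Suppose that its subwords of length at most $4T$ are geodesic in $\Gamma$. Then $V$ is nontrivial in $\Gamma$ and is a quasi-geodesic with multiplicative constant $3$, so it is $O(1)$-close to a geodesic. By Theorem \ref{thm:green}, it has a subword of length between $0.9T$ and $4T$ that equals, in $\bar\Gamma$, a word of length at most $0.07T+O(1)$. In every case, then, $V$ has a subword of length at most $4T$ that can be shortened in $\bar\Gamma$. So $\bar\Gamma$ has a finite Dehn presentation and is hyperbolic.

Suppose that the image of $w$ in $\bar\Gamma$ has finite order $m>1$. Take $w$ shortest among the elements whose images are conjugate to this one. Apply Theorem \ref{thm:green} to $w^m$. The line of $w$ has a subpath $\pi$ that is $O(1)$-close to a geodesic subpath, of length at least $0.93T$, of some $xY$.

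If $|w|\geq0.6T$, then a cyclic shift of $w$ has a subword of length $\lfloor0.6T\rfloor$ that equals, in $\bar\Gamma$, a word of length $0.4T+O(1)$. This contradicts minimality. If $|w|<0.6T$, then $\pi$ and $w\pi$ share a subpath of diameter at least $0.3T$, which is $O(1)$-close to both $xY$ and $wxY$. By $(*)$, $x^{-1}wx\in\langle r\rangle$. So $w$ is trivial in $\bar\Gamma$, again a contradiction.
\end{proof}

\subsection{Adding one polygon}

From now on, $k=2001$.

\begin{proposition}\label{prop:polygon}
Let $e\neq g\in\Gamma$, and let $H$ be its centralizer. Let $g_1,\dots,g_k\notin H$, and let $S\subset\Gamma\setminus H$ be finite. Then there are $h_1,\dots,h_k\in\langle g\rangle$ and a torsion-free hyperbolic quotient $\bar\Gamma$ such that
\begin{itemize}
\item[(1)] $g_1h_1\cdots g_kh_k$ is trivial in $\bar\Gamma$;
\item[(2)] if $(f_i)\in S^k$ and $f_1h_1\cdots f_kh_k$ is trivial in $\bar\Gamma$, then $(f_i)$ has the form \eqref{eq:gauge} in $\Gamma$.
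\end{itemize}
The quotient map can be taken injective on any prescribed finite set.
\end{proposition}
\begin{proof}
Assume that $S$ contains the $g_i$. The group $H$ is infinite cyclic, quasiconvex and malnormal. Hence, for each $\kappa$, the $\kappa$-neighborhoods of two distinct left cosets of $H$ meet in a set of uniformly bounded diameter. We orient each coset by right multiplication by $g$.

Put $h_i=g^{(k+i)N}$ for $1\leq i\leq k$. Let $\lambda$ be $N$ times the stable length of $g$, so that $|h_i|=(k+i)\lambda+O(1)$. For $\mathbf f=(f_i)\in S^k$, put $w(\mathbf f)=f_1h_1\cdots f_kh_k$. Extend $f_i$ and $h_i$ periodically, and define points $p_i$, $i\in\mathbb Z$, by
\[
p_1=f_1,\qquad p_{i+1}=p_ih_if_{i+1}.
\]
Let $\gamma(\mathbf f)$ be a $w(\mathbf f)$-invariant path made of the \textbf{sides} $[p_i,p_ih_i]$ and of geodesics of length $O(1)$ joining them.

The $i$-th side runs forward along the coset $p_iH$, and consecutive cosets are distinct. So the Gromov products at the corners are $O(1)$. For large $N$, it follows that $\gamma(\mathbf f)$ is a quasi-geodesic with constants independent of $N$. It also follows that $|w(\mathbf f)|$ and $\|w(\mathbf f)\|$ both equal $\sum_{i=1}^k|h_i|+O(1)$.

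\textbf{Claim.} Let $\gamma,\gamma'$ be translates of two such paths. Suppose that a subpath of $\gamma$, made of at least three consecutive sides, lies $O(1)$-close to $\gamma'$. For large $N$, these sides run along the same cosets as consecutive sides of $\gamma'$, in the same order and with the same indices modulo $k$.

Indeed, each of these sides stays close to a subpath of $\gamma'$. It can follow a side along a different coset only for a distance $O(1)$. So, up to $O(1)$, it lies within a single side of $\gamma'$ along the same coset, which we call its partner. Consecutive sides have distinct partners that come $O(1)$-close to each other. These partners are therefore adjacent, and their common corner is $O(1)$-close to the corresponding corner of $\gamma$. A side and its partner have the same direction, so the order is preserved. Finally, an inner side has the same length as its partner up to $O(1)$, and this determines its index modulo $k$. The Claim is proved.

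Let $\mathbf g=(g_i)$, $r=w(\mathbf g)$ and $T=\|r\|$. The line of $r$ is $O(1)$-close to $\gamma(\mathbf g)$. For large $N$ we have $T/200\geq15k\lambda$, while each side has length at most $2k\lambda+O(1)$. So the Claim applies to any $x$ as in $(*)$. It shows that, for some $m$, the element $xr^m$ stabilizes two distinct cosets of $H$. By malnormality, $xr^m=e$. Thus Lemma \ref{lem:sc} applies, and $\bar\Gamma=\Gamma/\langle\!\langle r\rangle\!\rangle$ has all the required properties except possibly (2).

Suppose that $w(\mathbf f)$ is trivial in $\bar\Gamma$. Its length in $\Gamma$ is $T+O(1)$, so $w(\mathbf f)=xr^{\pm1}x^{-1}$ by Lemma \ref{lem:sc}(1). Then $\gamma(\mathbf f)$ and $x\gamma(\mathbf g)$ have the same endpoints at infinity, and are $O(1)$-close. By the Claim, the sign is $+$.

Let $p_i'$ be the points defined by $\mathbf g$. After multiplying $x$ on the right by a power of $r$, the Claim gives $p_i=xp_i'b_{i+1}^{-1}$ with $b_{i+1}\in H$ for all $i$. The sequence $(b_i)$ is $k$-periodic, because $p_{i+k}=w(\mathbf f)p_i$ and $p'_{i+k}=rp_i'$. Since $H$ is abelian,
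\[
f_i=h_{i-1}^{-1}p_{i-1}^{-1}p_i=b_ig_ib_{i+1}^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monster}]
Let $\Gamma_0$ be the given group. Enumerate all tuples $(g,g_1,\dots,g_k,S)$, where $g,g_i\in\Gamma_0$ and $S\subset\Gamma_0$ is finite. We build torsion-free hyperbolic quotients $\Gamma_0\to\Gamma_1\to\cdots$. We also keep a growing finite list of elements that must stay nontrivial. It starts with one nontrivial commutator.

At step $j$, consider the image of the $j$-th tuple in $\Gamma_j$. If $g$ commutes with some $g_i$ or with some element of $S$, put $\Gamma_{j+1}=\Gamma_j$. Otherwise, apply Proposition \ref{prop:polygon}, keeping the listed elements nontrivial. Then add to the list all products $f_1h_1\cdots f_kh_k$, with $(f_i)\in S^k$, that are nontrivial in $\Gamma_{j+1}$.

The direct limit $G$ is torsion-free and non-abelian. Let $e\neq g\in G$, and let $H$ be its centralizer. Any finite set of relations of $G$ already holds in some $\Gamma_j$. Hence $H$ is abelian and malnormal, and $G$ is I.C.C. Lifts of elements outside $H$ commute with a lift of $g$ at no stage, so all the relevant tuples have been treated. Thus $(G,H,\langle g\rangle)$ has rigid $k$-gons. By Corollary \ref{cor:scalar}, the only subfactor containing $u_g$ is $LG$.

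A non-abelian subgroup $J\leq G$ has an infinite proper malnormal subgroup, namely the centralizer in $J$ of a nontrivial element. So $LJ$ is a factor, and $J=G$. Every proper subgroup of $G$ is therefore contained in a malnormal centralizer, and $G$ is simple. Finally, $G$ has property (T) if $\Gamma_0$ does, for instance if $\Gamma_0$ is a torsion-free cocompact lattice in $Sp(2,1)$.
\end{proof}

\section{A malnormal maximal subgroup of a free group}\label{sec:free}

Here the ambient group is fixed and the subgroup grows. We use folded graphs as in \cite{stallings}. Let $a,b$ be two members of a free basis of $F_n$. Call a subgroup \textbf{admissible} if it is finitely generated, malnormal, and meets every conjugate of $\langle a\rangle$ trivially.

\begin{lem}\label{lem:free}
Let $J$ be admissible, let $g_1,g_2,g_3\notin J$, and let $S$ be a finite set containing the $g_i$. There are an admissible subgroup $J'\geq J$ and $h_1,h_2,h_3\in J'$ such that $(g_1,g_2,g_3)$ is the unique solution in $S^3$ of $f_1h_1f_2h_2f_3h_3=e$.
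\end{lem}
\begin{proof}
Choose integers $1\ll m_1\ll m_2\ll M_1\ll M_2$. Put
\[
h_i=a^{m_i}ba^{M_i}ba^{m_i}\quad(i=1,2),\qquad h_3=(g_1h_1g_2h_2g_3)^{-1}.
\]
For $f_i\in S$, the reduced form of $f_1h_1f_2h_2f_3$ contains each block $ba^{M_i}b$ exactly once. So it determines $f_1,f_2,f_3$, which proves uniqueness.

Let $\mathcal S$ be the Schreier graph of the right cosets of $J$, with base vertex $o$. Let $\mathcal T$ be a disjoint copy of the Cayley tree. Let $\Delta_0$ be the union of the segment $[e,g_2]\subset\mathcal T$ and a finite connected subgraph of $\mathcal S$. We take this subgraph to contain the core and the paths from $o$ labelled $g_1$ and $g_3^{-1}$. We will attach four new arcs, as follows:
\[
\begin{array}{lll}
\alpha_i\ (i=1,2)&\text{from }oa^{m_i}\text{ to }oa^{-m_i},&\text{labelled }ba^{M_i}b;\\
\alpha_1'&\text{from }og_1a^{m_1}\text{ to }a^{-m_1}\in\mathcal T,&\text{labelled }ba^{M_1}b;\\
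\alpha_2'&\text{from }g_2a^{m_2}\in\mathcal T\text{ to }og_3^{-1}a^{-m_2},&\text{labelled }ba^{M_2}b.
\end{array}
\]
All $a$-orbits in $\mathcal S$ are infinite, and $og_1\neq o\neq og_3^{-1}$. So the eight endpoints are distinct and lie outside $\Delta_0$. Let $\Delta\subset\mathcal S\sqcup\mathcal T$ be $\Delta_0$ together with the $a$-paths leading to these endpoints. None of the endpoints meets a $b$-edge of $\Delta$. Attaching the arcs to $\Delta$ therefore gives a connected folded graph $\Delta'$.

Let $J'$ be the group of labels of loops at $o$ in $\Delta'$. It contains $J$ and $h_1,h_2,h_3$. It meets every conjugate of $\langle a\rangle$ trivially, because $\Delta'$ has no $a$-cycle. We may assume that $M_1$ exceeds the number of vertices of $\Delta$. Then $ba^{M_i}b$ can be read only along $\alpha_i$ and $\alpha_i'$.

Suppose that $J'$ is not malnormal. Then a nonempty cyclically reduced word labels closed paths at two distinct vertices of $\Delta'$. Since $\Delta'$ is folded, the two paths are at distinct vertices at all times. They cannot both lie in $\Delta$, because $J$ is malnormal and $\mathcal T$ is a tree. Whenever one of them crosses $\alpha_i$, the other crosses $\alpha_i'$, and conversely.

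So one of the paths enters $\mathcal T$. After reversing the word if necessary, it enters along $\alpha_1'$, reads $a^{m_1}g_2a^{m_2}$, and leaves along $\alpha_2'$. Meanwhile, the other path goes from the end of $\alpha_1$ to the start of $\alpha_2$ without crossing an arc, so it stays in $\mathcal S$. This gives $og_2=o$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Enumerate all tuples $(g_1,g_2,g_3,S)$ with $g_i\in S$ and $S$ finite. Start from the trivial subgroup, and apply Lemma \ref{lem:free} whenever the $g_i$ lie outside the current subgroup. The union $H$ of the resulting chain is malnormal and meets $\langle a\rangle$ trivially, so it has infinite index. It is a non-abelian free group, so $LH$ is a factor.

Let $LH\subsetneq Q\subset LF_n$. Choose $x\in Q\ominus LH$ and $g\notin H$ with $\hat x(g)\neq0$. Let $y\in LF_n\ominus Q$ and $g'\notin H$. We have
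\[
\tau(xu_{h_1}xu_{h_2}yu_{h_3})=0\qquad\text{for all }h_1,h_2,h_3\in H .
\]
For any finite set $S$ containing $g$ and $g'$, we can choose the $h_i$ so that $(g,g,g')$ is the only solution in $S^3$ of $f_1h_1f_2h_2f_3h_3=e$. Lemma \ref{lem:approx} then gives $\hat x(g)^2\hat y(g')=0$. Hence $y=0$, and $Q=LF_n$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The three constructions give different amounts of information. In Theorems \ref{thm:affine} and \ref{thm:monster}, Corollary \ref{cor:scalar} lists all the intermediate von Neumann algebras. In Theorem \ref{thm:mcduff}, we control only the intermediate subfactors. Indeed, $D=P\ot LH$ contains our masa and is not of the form \eqref{eq:block}. In Theorem \ref{thm:free}, the bimodule $L^2(LF_n)\ominus L^2(LH)$ is a multiple of the coarse $LH$-bimodule, as it is for a freely complemented subfactor. So the bimodule alone cannot detect maximality.

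We close with two questions that our arguments do not settle.

\begin{question}
Does every II$_1$ factor with property Gamma, with a Cartan subalgebra, or with property (T) have a masa that is contained in no proper subfactor?
\end{question}

Theorem \ref{thm:monster} concerns subfactors that contain a nontrivial group element. A full analogue of a Tarski monster would need no such assumption.

\begin{question}
Is there a non-hyperfinite II$_1$ factor all of whose proper irreducible subfactors are hyperfinite?
\end{question}

\end{document}
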